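\documentclass[10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{times,amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\leq{\leqslant}
\def\geq{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dH}{\dim_{\mathrm{H}}}
\newcommand{\dB}{\dim_{\mathrm{B}}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Sharp lower bounds on the dimension of Rauzy gaskets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Rauzy gasket $R_d$ is the limit set of $d+1$ parabolic projective maps of the $d$-simplex.

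Gutiérrez-Romo and Matheus proved that $\dH(R_2)>1.19$. This dimension was later identified with the affinity exponent by Jiao--Li--Pan--Xu and by Jurga, and computed to four decimal places by De Leo.

We show that, for every $d\geq2$, the Hausdorff and box dimensions of $R_d$ equal the affinity exponent, and that the Hausdorff measure of $R_d$ in this dimension is zero. We deduce the asymptotically sharp bound $\dH(R_d)>\log_2(d+1)$.
\end{abstract}
\maketitle

\section{Introduction}

Rauzy gaskets describe the letter frequencies of episturmian words \cite{AS}, and their semigroups govern the growth of integer points on Markoff--Hurwitz varieties \cite{Ba,GMR}. The planar one also parametrizes the chaotic directions in an instance of Novikov's problem \cite{DD}.

Fix $d\geq2$ and put $n=d+1$. Let $\Delta=\{x\in\R_+^n:x_1+\dots+x_n=1\}$. For $1\leq i\leq n$, let $M_i$ be the identity matrix with its $i$-th row replaced by $(1,\dots,1)$, and let $f_i\colon\Delta\to\Delta$ be its projectivization. For a word $w=w_1\cdots w_m$, write $M_w=M_{w_1}\cdots M_{w_m}$, $f_w=f_{w_1}\circ\dots\circ f_{w_m}$ and $\Delta_w=f_w(\Delta)$. The \emph{Rauzy gasket} (or Levitt--Yoccoz gasket) is
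\[R_d=\bigcap_{m\geq1}\bigcup_{|w|=m}\Delta_w.\]

Denote by $\sigma_0(g)\geq\dots\geq\sigma_d(g)$ the singular values of $g\in\SL_n(\R)$. For $0\leq s\leq d$, set
\[\varphi^s(g)=\prod_{j=1}^d\left(\frac{\sigma_j(g)}{\sigma_0(g)}\right)^{\theta_j(s)},\qquad\theta_j(s)=\min\{1,\max\{0,s-j+1\}\}.\]
The \emph{affinity exponent} $s_d$ is the infimum of the $s$ such that $\sum_w\varphi^s(M_w)<\infty$.

Novikov and Maltsev conjectured that $1<\dH(R_2)<2$. The upper bound is a theorem of Avila--Hubert--Skripchenko \cite{AHS}, later sharpened in \cite{Fo,PS}. The lower bound is due to Gutiérrez-Romo--Matheus \cite{GM}, who obtained $\dH(R_2)>1.19$. Afterwards, Jiao--Li--Pan--Xu \cite{LPX,JLPX} and Jurga \cite{J} proved that $\dH(R_2)=s_2$. The explicit lower bound rose to $3/2$ in \cite{JLPX}, and to $1.6196$ in the work of Sewell \cite{Se}, who also showed that $\dB(R_2)=\dH(R_2)$. Recently, De Leo \cite{DL} certified by computer that $1.6853<s_2<1.6854$.

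Much less is known for $d\geq3$. Fougeron \cite{Fo} showed that $\dH(R_d)<d$. De Leo \cite{DL} showed that $\dH(R_3)\leq2.3885$, and gave lower bounds for the affinity exponent and the upper box dimension. To our knowledge, the best lower bound on $\dH(R_d)$ has been the value $1.6853$ inherited from a two-dimensional face.

Our main result gives the optimal lower bound for all $d$, and settles the critical case:

\begin{theorem}\label{t.A}
For every $d\geq2$, we have $\dH(R_d)=\dB(R_d)=s_d$ and $\mathcal H^{s_d}(R_d)=0$.
\end{theorem}

It leads to explicit estimates, which require no computer:

\begin{theorem}\label{t.B}
For every $d\geq2$, we have $\log_2(d+1)<\dH(R_d)<d$. In particular, $2<\dH(R_3)<3$. Moreover, as $d\to\infty$,
\[\dH(R_d)=\log_2(d+1)+\frac{1+o(1)}{\log2}\,d^{-\log_2(3/2)}.\]
\end{theorem}

For $d=2$, the new assertion is $\mathcal H^{s_2}(R_2)=0$; we do not narrow De Leo's numerical interval. By contrast, the Apollonian gasket has positive Hausdorff measure in its dimension \cite{Su,MU}.

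The main ingredient is a dimension formula for stationary measures on projective spaces of any dimension (Theorem \ref{t.C}). In the projective plane, such formulas were obtained in \cite{LPX,J}. For affine systems, the analogous problem was solved by Bárány--Hochman--Rapaport \cite{BHR} in the plane, and recently by Li--Pan--Zhang \cite{LPZ} in $\R^d$. Our proof does not use these results. It compares two nearby projections at the scale of their distance, an idea that we take from Wu's work on projection theorems \cite{W}; see also \cite{LPTX} for non-linear planar systems.

Section \ref{s.lower} contains the lower bounds and the estimates on $s_d$. Section \ref{s.upper} contains the covering arguments.

\section{Lower bounds on the Hausdorff dimension of Rauzy gaskets}\label{s.lower}

We first compute the dimension of stationary measures of positive matrices. We then find such measures on $R_d$ with dimension close to $s_d$, and finally we estimate $s_d$.

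The letter $C$ denotes a constant that may change from line to line, and $\asymp$ means equality up to bounded factors. We write $H$ for Shannon entropy and $I$ for mutual information.

\subsection{General framework}

Let $(g_a)_{a\in A}$ be a finite family of matrices in $\SL_n(\R)$ with positive entries, generating a Zariski dense semigroup. Let $\omega_1,\omega_2,\dots$ be i.i.d.\ letters whose law has full support in $A$. Put $\omega_1^m=(\omega_1,\dots,\omega_m)$ and $G_m=g_{\omega_1}\cdots g_{\omega_m}$. The projective images of $\Delta$ under $G_m$ shrink to a point $x$. Its law $\mu$ is the stationary measure, and its support $K$ is a compact subset of the interior of $\Delta$.

A \emph{flag} is a chain $F=(F_0\subset\dots\subset F_d)$ of spaces of row vectors with $\dim F_j=j+1$. Matrices act on flags on the right. We use the following facts. The first three are classical theorems of Furstenberg, Guivarc'h--Raugi and Goldsheid--Margulis (see \cite{BQ}). The last one is due to Rapaport \cite{R}, and holds for every finitely supported, strongly irreducible and proximal random product.
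\begin{enumerate}
\item[(F1)] The almost sure limits $\lambda_j=\lim\frac1m\log\sigma_j(G_m)$ satisfy $\lambda_0>\dots>\lambda_d$.
\item[(F2)] For each non-zero $v\in\wedge^{j+1}\R^n$, almost surely $\frac1m\log\|v\,(\wedge^{j+1}G_m)\|\to\lambda_0+\dots+\lambda_j$.
\item[(F3)] There is a unique stationary probability measure $\eta$ on flags. It gives no mass to the flags for which the Plücker coordinates of $F_j$ satisfy a given non-trivial linear equation. If $F$ has law $\eta$ and is independent of $\omega$, then the map $(F,\omega_1,\omega_2,\dots)\mapsto(Fg_{\omega_1},\omega_2,\dots)$ is measure-preserving and ergodic.
\item[(F4)] The measure $\mu$ is exact dimensional.
\end{enumerate}
By (F4), $\dim\mu$ is also the entropy dimension of $\mu$, and $\dH(K)\geq\dim\mu$. Put $\chi_j=\lambda_0-\lambda_j$, so that $0<\chi_1<\dots<\chi_d$.

\begin{theorem}\label{t.C}
The dimension of $\mu$ is the unique $s\in[0,d]$ such that
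\[\sum_{j=1}^d\theta_j(s)\chi_j=I(\omega_1;x).\]
\end{theorem}

We begin by choosing coordinates in which the maps are affine. The flags whose line $F_0$ is spanned by a non-negative vector form a compact invariant set $\mathcal F$, which therefore carries $\eta$. For $F\in\mathcal F$, choose measurably an orthonormal basis $\ell_0^F,\dots,\ell_d^F$ with $F_j=\langle\ell^F_0,\dots,\ell^F_j\rangle$ and $\ell_0^F\geq0$. Define
\[X^F_j(x)=\frac{\ell^F_jx}{\ell^F_0x},\qquad1\leq j\leq d.\]
The denominator is bounded below on $K$. Hence $X^F\colon K\to\R^d$ is bounded and bi-Lipschitz, uniformly in $F$.

Let $F$ have law $\eta$ and be independent of $\omega$. Write $X=X^F(x)$ and $X_{\leq j}=(X_1,\dots,X_j)$. Let $X^{(m)}$ be the vector defined in the same way from $(FG_m,\omega_{m+1},\omega_{m+2},\dots)$. There is a lower triangular matrix $T$, with the same singular values as $G_m$, such that $\ell_j^FG_m=\sum_{i\leq j}T_{ji}\ell_i^{FG_m}$. Thus
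\begin{equation}\label{e.affine}
X_j=\frac{T_{j0}}{T_{00}}+\sum_{i=1}^j\frac{T_{ji}}{T_{00}}X^{(m)}_i.
\end{equation}
By (F2), $\frac1m\log|T_{00}\cdots T_{jj}|\to\lambda_0+\dots+\lambda_j$. For $i\leq j$, the product $T_{00}\cdots T_{i-1,i-1}T_{ji}$ is a minor of $T$, so its modulus is at most $\sigma_0(G_m)\cdots\sigma_i(G_m)$. By bounded convergence, there are functions $\eps_m\geq0$ of $(F,\omega_1^m)$ with $\E\eps_m=o(m)$ and
\begin{equation}\label{e.sizes}
|T_{ji}/T_{00}|\leq e^{-m\chi_i+\eps_m},\qquad|T_{jj}/T_{00}|\geq e^{-m\chi_j-\eps_m}\qquad(1\leq i\leq j\leq d).
\end{equation}

For $t\geq0$, let $[z]_t$ be the dyadic interval containing $z$ whose length lies in $[e^{-t},2e^{-t})$. Set
\[h_j=H(\omega_1\mid F,X_{\leq j}),\qquad\gamma_j=\frac{h_{j-1}-h_j}{\chi_j},\qquad\text{so that}\quad\sum_{j=1}^d\gamma_j\chi_j=I(\omega_1;x).\]
The next lemma is an entropy version of the Ledrappier--Young formula of \cite{R}. We prove it in the form that we need.

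\begin{lemma}\label{l.LY}
The following hold.
\begin{enumerate}
\item[(a)] $H([X_j]_t\mid F,X_{<j})=\gamma_jt+o(t)$. In particular, $0\leq\gamma_j\leq1$.
\item[(b)] Uniformly in $t_1\geq\dots\geq t_k\geq0$, as $t_1\to\infty$,
\[H([X_1]_{t_1},\dots,[X_k]_{t_k}\mid F)=\gamma_1t_1+\dots+\gamma_kt_k+o(t_1).\]
\item[(c)] If $\gamma_j>0$, then the law of $X_j$ given $(F,X_{<j})$ almost surely has no atoms.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $(F,\omega_1^m)$, the vectors $X_{\leq j}$ and $X^{(m)}_{\leq j}$ determine each other by \eqref{e.affine}. Moreover, $FG_m$ has law $\eta$. The chain rule then gives
\begin{equation}\label{e.chain}
H(\omega_1^m\mid F,X_{\leq j})=mh_j.
\end{equation}

(a) Let $\psi(t)=H([X_j]_t\mid F,X_{<j})$. Given $(F,\omega_1^m,X_{<j})$, the variable $X_j$ is an affine function of $X_j^{(m)}$ with slope $T_{jj}/T_{00}$. So, for $t\geq m\chi_j$,
\[H([X_j]_t\mid F,X_{<j},\omega_1^m)=\psi(t-m\chi_j)+O(1+\E\eps_m).\]
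The difference between $\psi(t)$ and the left side is $I([X_j]_t;\omega_1^m\mid F,X_{<j})$. By \eqref{e.chain}, it tends to $m\gamma_j\chi_j$ as $t\to\infty$. Summing along progressions of step $m\chi_j$, we get
\[\limsup_{t\to\infty}|\psi(t)/t-\gamma_j|\leq C(1+\E\eps_m)/m.\]
Now let $m\to\infty$.

(b) The lower bound follows from (a) and the chain rule. For the upper bound, we use induction on $k$. Let $m=\lfloor t_k/\chi_k\rfloor$ and $t_j'=t_j-m\chi_j$. Then $t_1'\geq\dots\geq t_k'\geq0$ and $t_k'<\chi_k$. By \eqref{e.chain}, conditioning on $\omega_1^m$ lowers the entropy by at most
\[I(X_{\leq k};\omega_1^m\mid F)=m(\gamma_1\chi_1+\dots+\gamma_k\chi_k).\]
By \eqref{e.affine} and \eqref{e.sizes}, the data $F$, $\omega_1^m$ and $([X_i^{(m)}]_{t_i'})_{i\leq k}$ determine each $X_j$, $j\leq k$, up to an error $Ce^{-t_j+\eps_m}$. Since $t_k'$ is bounded, the entropy in (b) is at most
\[m\sum_{j\leq k}\gamma_j\chi_j+H([X_1]_{t_1'},\dots,[X_{k-1}]_{t_{k-1}'}\mid F)+O(1+\E\eps_m).\]
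The induction hypothesis gives the result.

(c) Consider the event that $X_j$ is an atom of its law given $(F,X_{<j})$. This law is a finite mixture of the laws obtained by also fixing $\omega_1$. Almost surely, $X_j$ is an atom of the mixture if and only if it is an atom of the component indexed by $\omega_1$. Indeed, this component has positive weight, and it gives no mass to the countably many atoms of the mixture that are not its own. By \eqref{e.affine}, the event is therefore invariant under the map in (F3), so it has probability $0$ or $1$. In the second case the conditional laws are purely atomic, and dominated convergence gives $\psi(t)=o(t)$, that is, $\gamma_j=0$.
\end{proof}

Next, we produce pairs of typical flags whose $k$-th spaces differ essentially in one direction.

\begin{lemma}\label{l.pairs}
Fix $1\leq k<d$. There is $\delta>0$ with the following property. For each $0<\rho<1$, there are random flags $F,F'$, each of law $\eta$, a random number $\tau\neq0$ and a random basis $\ell_0',\dots,\ell_k'$ of $F_k'$ such that the family $\log(|\tau|/\rho)$ is tight and, in probability as $\rho\to0$,
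\[\operatorname{dist}(F,F')=o(1),\qquad\ell_j'=\ell_j^F+o(\rho^{1+\delta})\quad(j<k),\qquad\ell_k'=\ell_k^F+\tau\ell_{k+1}^F+o(\rho).\]
\end{lemma}

\begin{proof}
Let $L_m=g_{\omega_m}\cdots g_{\omega_1}$, and let $g$ be the first $L_m$ with $\sigma_{k+1}(L_m)/\sigma_k(L_m)\leq\rho$. Write $g=O_1DO_2$, with $O_1,O_2$ orthogonal and $D=\operatorname{diag}(\sigma_0,\dots,\sigma_d)$. Then $\sigma_{k+1}/\sigma_k\asymp\rho$. Choose $0<\delta<\min_j(\lambda_j-\lambda_{j+1})/(\lambda_k-\lambda_{k+1})$. The products $L_m$ have the same exponents as $G_m$, so almost surely $\sigma_{j+1}/\sigma_j=o(\rho^\delta)$ for all $j$.

Let $E,E'$ be flags of law $\eta$, independent of each other and of $\omega$. Put $F=Eg$ and $F'=E'g$. For a continuous function $u$, the sequence $\int u(EL_m)\,d\eta(E)$ is a bounded martingale. By optional stopping, $F$ and $F'$ have law $\eta$.

By (F3), the flags $EO_1$ and $E'O_1$ are almost surely spanned by the successive rows of upper unitriangular matrices $U$ and $U'$. The entry $U_{k,k+1}$ is a ratio of two Plücker coordinates, so $b=U'_{k,k+1}-U_{k,k+1}$ is almost surely non-zero. Given $O_1$, the probability that $\|U\|$, $\|U'\|$ and $1/|b|$ are all less than $N$ is lower semicontinuous in $O_1$, and increases to $1$ with $N$. By Dini's theorem the convergence is uniform in $O_1$. So these three quantities are tight.

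It follows that $D^{-1}UD$ and $D^{-1}U'D$ tend to the identity in probability, whence $\operatorname{dist}(F,F')=o(1)$. The rows $v_0,\dots,v_d$ of $D^{-1}UDO_2$ form an almost orthonormal basis adapted to $F$. Thus $\ell_j^F$ is $\pm v_j$ plus a combination of $v_0,\dots,v_j$ with coefficients $o(1)$.

Bring the rows $0,\dots,k$ of $U'U^{-1}$ to reduced echelon form. This leaves row $k$ unchanged. It shows that $F_k'=\{v+\Theta v:v\in F_k\}$, where $\Theta$ is the linear map given by
\[\Theta v_j=\sum_{l>k}b_{jl}\frac{\sigma_l}{\sigma_j}v_l\qquad(j\leq k),\]
the $b_{jl}$ are tight, and $b_{k,k+1}=b$. Every term with $(j,l)\neq(k,k+1)$ is $o(\rho^{1+\delta})$. It remains to take $\ell_j'=\ell_j^F+\Theta\ell_j^F$ and $\tau=\pm b\,\sigma_{k+1}/\sigma_k$, with the appropriate sign.
\end{proof}

The following proposition is the key step.

\begin{proposition}\label{p.key}
Let $1\leq k<d$. If $\gamma_{k+1}>0$, then $\gamma_k=1$.
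\end{proposition}

\begin{proof}
For each flag $F$, regard $Y_F=X^F_{\leq k}$ and $W_F=X^F_{k+1}$ as random variables on $(K,\mu)$. Let $\nu_F$ be the law of $Y_F$, and put
\[\xi_F=W_F-\E_\mu(W_F\mid Y_F),\qquad V_F(Y_F)=\E_\mu(\xi_FW_F\mid Y_F).\]
These functions are uniformly bounded, and we take versions that are jointly measurable in the flag and the point. The function $V_F$ is the conditional variance of $W_F$. By Lemma \ref{l.LY}(c), it is positive $\nu_F$-almost everywhere, for $\eta$-almost every $F$.

Let $Z$ be a standard Gaussian vector in $\R^k$. For $r^{1+\delta}\leq r'\leq r$, let $\phi$ be the density of $\widetilde Z=(r'Z_1,\dots,r'Z_{k-1},rZ_k)$. In the first two steps, limits are taken as $r\to0$ and are uniform in $r'$.

\smallskip
\emph{Step 1. The bounded function $J(F)=r\|\partial_k\phi*(V_F\nu_F)\|_{L^1}$ satisfies $\int J\,d\eta\to0$.}

Fix $0<\eps<1$ and apply Lemma \ref{l.pairs} with $\rho=\eps r$. The error terms in this step are meant in probability. By Lusin's theorem, the map $F\mapsto\xi_F\in L^1(\mu)$ is uniformly continuous on compact sets of $\eta$-measure arbitrarily close to $1$. Both $F$ and $F'$ have law $\eta$ and their distance tends to $0$, so
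\begin{equation}\label{e.lusin}
\|\xi_F-\xi_{F'}\|_{L^1(\mu)}=o(1).
\end{equation}
Define $Y'(x)=(\ell_j'x/\ell_0'x)_{1\leq j\leq k}$. Since $k\geq1$, we have $\ell_0'=\ell_0^F+o(\rho^{1+\delta})$. Hence, uniformly on $K$,
\[Y'=Y_F+\tau W_Fe_k+(o(r'),\dots,o(r'),o(r)).\]
We have $\|\partial_j\phi\|_{L^1}\leq1/r'$ for $j<k$, $\|\partial_k\phi\|_{L^1}\leq1/r$ and $\|\partial_k^2\phi\|_{L^1}\leq2/r^2$. Taylor's formula gives, uniformly on $K$,
\begin{equation}\label{e.taylor}
\|\phi(\cdot-Y')-\phi(\cdot-Y_F)+\tau W_F\,\partial_k\phi(\cdot-Y_F)\|_{L^1}\leq C\tau^2/r^2+o(1).
\end{equation}
Now $Y'$ is a function of $Y_{F'}$, because the $\ell_j'$ belong to $F_k'$. Therefore, for all $y\in\R^k$,
\[\int\xi_{F'}\,\phi(y-Y')\,d\mu=0=\int\xi_F\,\phi(y-Y_F)\,d\mu.\]
Integrate the function in \eqref{e.taylor} against $\xi_F\,d\mu$, and use these two identities and \eqref{e.lusin}. We obtain
\[|\tau|\,\|\partial_k\phi*(V_F\nu_F)\|_{L^1}\leq C\tau^2/r^2+o(1).\]
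As $r/|\tau|$ is tight for fixed $\eps$, this reads $J(F)\leq C\eps|\tau|/\rho+o(1)$. The law of $J(F)$ does not depend on $\eps$, and $|\tau|/\rho$ is tight uniformly in $\rho$. Since $\eps$ is arbitrary, $J\to0$ in probability, and Step 1 follows.

\smallskip
\emph{Step 2. The density $p_F=\phi*\nu_F$ satisfies $\int r\|\partial_kp_F\|_{L^1}\,d\eta\to0$.}

Let $\eps>0$. Since $V_F>0$, there is a compactly supported continuous function $(F,y)\mapsto q_F(y)$ with $\iint|1-q_FV_F|\,d\nu_F\,d\eta<\eps$. Replacing $\nu_F$ by $q_FV_F\nu_F$ changes the integral to be estimated by at most $\eps$. The kernels $r|\partial_k\phi|$ have mass at most $1$ and concentrate at the origin. By uniform continuity of $q$,
\[r\|\partial_k\phi*(q_FV_F\nu_F)\|_{L^1}\leq\|q\|_\infty J(F)+o(1).\]
Step 1 now gives the claim.

\smallskip
\emph{Step 3. Conclusion.}

Let $\mathsf h(p_F)=-\int p_F\log p_F$ be the differential entropy of $Y_F+\widetilde Z$, where $Z$ is independent of $Y_F$. Put
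\[S=\E(Z_k\mid Y_F+\widetilde Z)=-r\,\frac{\partial_kp_F}{p_F}(Y_F+\widetilde Z).\]
Then $\E|S|=r\|\partial_kp_F\|_{L^1}$ and $\E S^4\leq3$. For fixed $r'$, the heat equation $\partial_rp_F=r\partial_k^2p_F$ gives de Bruijn's identity $r\partial_r\mathsf h(p_F)=\E S^2$. By Hölder's inequality,
\[0\leq r\,\partial_r\mathsf h(p_F)\leq3^{1/3}\left(r\|\partial_kp_F\|_{L^1}\right)^{2/3}.\]
Fix $r'=e^{-(1+\delta)t}$ and let $r$ increase from $r'$ to $e^{-t}$. By Step 2, $\int\mathsf h(p_F)\,d\eta$ increases by $o(t)$ as $t\to\infty$.

We compute this increase in a second way. Write $e^{-t_1},\dots,e^{-t_k}$ for the standard deviations of the coordinates of $\widetilde Z$. Then $I(Y_F;Y_F+\widetilde Z)=\mathsf h(p_F)+\sum t_j+O(1)$. This mutual information differs by $O(1)$ from the entropy of $([X^F_j]_{t_j})_{j\leq k}$, because the noise has the size of the cells. By Lemma \ref{l.LY}(b),
\[\int\mathsf h(p_F)\,d\eta=\sum_{j\leq k}(\gamma_j-1)t_j+o(t).\]
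So the increase equals $(1-\gamma_k)\delta t+o(t)$, and $\gamma_k=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.C}]
By (F4) and Lemma \ref{l.LY}(b), the dimension of $\mu$ is $s=\gamma_1+\dots+\gamma_d$. By Proposition \ref{p.key}, all the $\gamma_j$ before the last non-zero one equal $1$. Hence $\gamma_j=\theta_j(s)$ for all $j$, and $\sum\theta_j(s)\chi_j=I(\omega_1;x)$. The left side is strictly increasing in $s$.
\end{proof}

\subsection{The Rauzy gaskets}

From now on, constants depend only on $d$ unless otherwise indicated. For an integer $0\leq k<d$ and $k\leq s\leq k+1$, we have
\begin{equation}\label{e.wedge}
\varphi^s(g)=\|\wedge^{k+1}g\|^{k+1-s}\,\|\wedge^{k+2}g\|^{s-k}\,\|g\|^{-1-s}.
\end{equation}
We abbreviate $\varphi^s(M_w)$ to $\varphi^s(w)$. Let $\one=(1,\dots,1)^T$, let $c_j(w)$ be the sum of the $j$-th column of $M_w$, and let $\|M_w\|_1=\sum_jc_j(w)$. Then
\begin{equation}\label{e.columns}
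c_i(wi)=c_i(w),\qquad c_j(wi)=c_j(w)+c_i(w)\quad(j\neq i).
\end{equation}
Call a word \emph{regular} if it is a single letter or ends with two distinct letters. A set of words is \emph{prefix-free} if none of its elements is a prefix of another.

\begin{lemma}\label{l.basic}
The following hold.
\begin{enumerate}
\item[(a)] If $w$ ends with $i$, then $c_j(w)\geq\frac12\max c(w)$ for $j\neq i$. If $w$ is regular, then $\frac32\leq\max c(w)/\min c(w)\leq3$.
\item[(b)] The second singular value $\sigma_1(M_w)$ is at most $2\sqrt n$.
\item[(c)] The matrices $M_w$ are Zariski dense in $\SL_n(\R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The inequalities $c_j\leq c_k+c_l$, for distinct $j,k,l$, are preserved by \eqref{e.columns}. So at most one coordinate is less than half of the maximum. After the letter $i$, the smallest coordinate is $c_i$, which proves the first claim. Appending $j\neq i$ produces the ratio $1+\max_{l\neq j}c_l/c_j\in[\frac32,3]$. For a single letter, the ratio is $2$.

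(b) The argument follows Avila--Delecroix \cite{AD}. Let $v$ be a row vector with $vM_w\one=0$. For each prefix $u$ of $w$, the vector $vM_u$ is orthogonal to a positive vector, so the interval spanned by its coordinates contains $0$. Multiplying by $M_i$ amounts to replacing the $i$-th coordinate by $0$ and then translating all coordinates equally. So the length of the interval never increases. Hence $\|vM_w\|_\infty\leq2\|v\|_\infty$ on a hyperplane, and the min-max principle applies.

(c) The matrices $E_{ij}=e_i(\one-e_j)^T$ are linearly independent, and $E_{ij}E_{kl}$ equals $E_{il}$ if $j\neq k$ and $0$ otherwise. The Zariski closure of a semigroup is a group. Since $M_i^m=\mathrm{Id}+mE_{ii}$, its Lie algebra contains the $E_{ii}$. For distinct $i,j,k$, it then contains
\[[E_{ii},E_{jj}]=E_{ij}-E_{ji}\quad\text{and}\quad[E_{kk},E_{ij}-E_{ji}]=(E_{jk}+E_{kj})-(E_{ik}+E_{ki}).\]
Together, these span a space of dimension $n+\binom n2+\binom n2-1=n^2-1$.
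\end{proof}

\begin{lemma}\label{l.connect}
For every $\eps>0$, there are $\kappa>0$ and a finite set $B$ of words, containing the empty word and the letters, with the following property. For all $1\leq j\leq n$ and all unit vectors $y,z\in\wedge^j\R^n$, we have $|\langle y,(\wedge^jM_b)z\rangle|\geq\kappa$ for all but at most $\eps|B|$ words $b\in B$.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the space of polynomial functions of degree at most $n$ on $\SL_n(\R)$, and let $D=\dim\mathcal P$. Choose words $b_1,b_2,\dots$ such that the evaluations at any $D$ of the $M_{b_i}$ are linearly independent on $\mathcal P$. This can be done inductively: each new matrix has to avoid finitely many proper subvarieties of the irreducible variety $\SL_n$, and Lemma \ref{l.basic}(c) applies.

Let $B$ consist of the empty word, the letters, and $b_1,\dots,b_N$ with $N>(D+n)/\eps$. A non-zero element of $\mathcal P$ vanishes at $M_b$ for at most $D+n$ words $b\in B$. The functions $g\mapsto\langle y,(\wedge^jg)z\rangle$ are non-zero, because $\wedge^j\R^n$ is irreducible. They form a compact subset of $\mathcal P$, which provides $\kappa$.
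\end{proof}

We now approximate from inside by positive subsystems, as is done for $d=2$ in \cite{JLPX,J}.

\begin{proposition}\label{p.lower}
$\dH(R_d)\geq s_d$.
\end{proposition}

\begin{proof}
Let $0<s<s'<s_d$. The series $\sum\varphi^{s'}(w)$ diverges. It still diverges when restricted to the words ending with $12\cdots n$, since appending a fixed word changes $\varphi^{s'}$ by a bounded factor. Such words are regular and their matrices are positive. For infinitely many integers $N$, those with $2^N\leq\|M_w\|_1<2^{N+1}$ contribute at least $N^{-2}$ to the series.

If $w$ is regular, then \eqref{e.columns} and Lemma \ref{l.basic}(a) give $\|M_{wu}\|_1\geq(1+\frac29|u|)\|M_w\|_1$. So, among the words just selected, those whose length is in a given class modulo $5$ form a prefix-free set. By Lemma \ref{l.basic}(b), $\varphi^s(w)\geq C^{-1}\|M_w\|_1^{s'-s}\varphi^{s'}(w)$. Hence one of these five finite sets, say $\mathcal W$, satisfies
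\[\Sigma=\sum_{w\in\mathcal W}\varphi^s(w)\geq C^{-1}N^{-2}\,2^{(s'-s)N}.\]

Let $\eps>0$ and take $B$ from Lemma \ref{l.connect}. Consider the positive matrices $g=M_wM_b$, where $w\in\mathcal W$ has probability $p_w=\varphi^s(w)/\Sigma$, and $b\in B$ is uniform and independent of $w$. The group that they generate contains every $M_i$. So their semigroup is Zariski dense, and Theorem \ref{t.C} applies. The measure $\mu$ is carried by $R_d$. The interiors of the $\Delta_w$, $w\in\mathcal W$, are disjoint, so $x$ determines the first word $w$. Thus
\begin{equation}\label{e.entropy}
I(\omega_1;x)\geq-\sum_wp_w\log p_w=\log\Sigma-\sum_wp_w\log\varphi^s(w).
\end{equation}

Fix $w$ and a unit vector $z\in\wedge^j\R^n$. Apply Lemma \ref{l.connect} with $y$ the direction most expanded by $\wedge^jM_w$. The ratio $\|\wedge^j(M_wM_b)z\|/\|\wedge^jM_w\|$ is then at least $\kappa$, except for a proportion at most $\eps$ of the words $b$. It is always at least $C_B^{-1}2^{-CN}$, where $C_B$ denotes a constant depending on $B$. Therefore
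\[\E\log\|(\wedge^jg)z\|\geq\sum_wp_w\log\|\wedge^jM_w\|-C\eps N-C_B.\]
This holds for every $z$, so by iteration the right side is a lower bound for $\lambda_0+\dots+\lambda_{j-1}$. Also, $\lambda_0\leq\sum p_w\log\|M_w\|+C_B$. By \eqref{e.wedge},
\[-\sum_j\theta_j(s)\chi_j\geq\sum_wp_w\log\varphi^s(w)-C\eps N-C_B.\]
Adding \eqref{e.entropy}, we get
\[I(\omega_1;x)-\sum_j\theta_j(s)\chi_j\geq\log\Sigma-C\eps N-C_B.\]
This is positive if we first take $\eps$ small and then $N$ large. Theorem \ref{t.C} gives $\dH(R_d)\geq\dim\mu>s$.
\end{proof}

\subsection{Explicit estimates}

Let $\beta_d$ be the critical exponent of $\sum_w\|M_w\|_1^{-\beta}$. It is Baragar's exponent for the Markoff--Hurwitz equation in $d+2$ variables \cite{Ba,DL}. Since $\log\varphi^s(g)$ is concave in $s$ and $\varphi^d(g)=\|g\|^{-n}$, we have $\varphi^s(w)\geq\|M_w\|^{-ns/d}$. By Lemma \ref{l.basic}(b), we also have $\varphi^s(w)\leq C\|M_w\|^{-s}$. Hence
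\begin{equation}\label{e.sandwich}
\min\{d,\tfrac dn\beta_d\}\leq s_d\leq\beta_d.
\end{equation}
The first inequality was observed in \cite{DL}. The next proposition refines Baragar's estimate $\beta_d=\log_2n+o(n^{-0.58})$. It uses the decomposition of words into runs of equal letters, as in \cite{GMR,DL}.

\begin{proposition}\label{p.asymp}
We have $\beta_d<n$ and $s_d<d$. Put $\delta_n=n^{-\log_2(3/2)}$. As $d\to\infty$, both $\beta_d$ and $s_d$ are equal to $\log_2n+(1/\log2+o(1))\delta_n$.
\end{proposition}

\begin{proof}
Let $\beta>1$. For $x\in\Delta$, the coordinates of $M_j^mx$ add up to $1+m(1-x_j)$. On functions of the \emph{states} $(x,i)$, where $x\in\Delta$ and $x_i\geq\frac12$, define
\[\mathcal Lu(x,i)=\sum_{j\neq i}\sum_{m\geq1}(1+m(1-x_j))^{-\beta}\,u(f_j^m(x),j).\]
The words with $q+1$ runs contribute $\sum_{i,m}\|M_i^m\|_1^{-\beta}\mathcal L^q1(f_i^m(\one/n),i)$ to the series. So the series diverges if $\inf\mathcal L1\geq1$, and converges if $\sup\mathcal L^q1<1$ for some $q$.

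The function $z(t)=\sum_{m\geq1}(1+m(1-t))^{-\beta}$ is increasing and convex, and $\mathcal L1(x,i)=\sum_{j\neq i}z(x_j)$ with $\sum_{j\neq i}x_j\leq\frac12$. Thus
\[d\,z(0)\leq\mathcal L1\leq(d-1)z(0)+z(\tfrac12).\]
For $\beta=n$, the right side is at most
\[(d-1)2^{2-d}(\zeta(3)-1)+8\zeta(3)-9\leq9\zeta(3)-10<1.\]
By continuity, $\beta_d<n$. For $d-1\leq s\leq d$, we have $\varphi^s(g)\leq\|g\|^{-n+n(d-s)}$, because $\sigma_d/\sigma_0\geq\|g\|^{-n}$. It follows that $s_d<d$.

Now fix $\eps\in\R$ and take $\beta=\log_2n+(1+\eps)\delta_n/\log2$. Since $z(0)=2^{-\beta}+3^{-\beta}+O(4^{-\beta})$ and $1/n=o(\delta_n)$, we find
\[d\,z(0)=1-\eps\delta_n+o(\delta_n).\]
Similarly, $z(\frac12)=\delta_n+o(\delta_n)$ and $z(0.3)=o(\delta_n)$. If $\eps<0$, the series therefore diverges for large $d$.

Suppose that $\eps>0$. At every state, $\mathcal L1=1+O(\delta_n)$ and $\mathcal L1\leq1+(1-\eps+o(1))\delta_n$. Call $(x,i)$ \emph{good} if $x_j\leq0.3$ for all $j\neq i$. At a good state, convexity gives
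\[\mathcal L1\leq d\,z(0)+2z(0.3)=1-(\eps+o(1))\delta_n.\]
Consider the Markov chain with transition operator $u\mapsto\mathcal Lu/\mathcal L1$. From any state, the transitions with $m=1$ and $x_j\leq0.1$ have total weight at least $(d-5)2^{-\beta}$, hence probability $1-o(1)$. Two such transitions lead to a good state, since $1.9^{-2}<0.3$. Now $\mathcal L^q1$ is the expected product of the values of $\mathcal L1$ at the first $q$ states. So, for fixed $q$,
\[\mathcal L^q1\leq1+(2-q\eps+o(1))\delta_n.\]
Taking $q>2/\eps$, we see that the series converges for large $d$. This proves the expansion of $\beta_d$. That of $s_d$ follows from \eqref{e.sandwich}, since $\beta_d/n=o(\delta_n)$.
\end{proof}

To get a bound valid for all $d$, we use the sharp entropy inequality for the complete graph due to Bristiel--Caputo \cite{BC}; see also Gu--Polyanskiy \cite{GP}. We include a proof.

\begin{lemma}\label{l.BC}
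Let $n\geq2$ and let $p=(p_1,\dots,p_n)$ be a positive probability vector. Then
\[\frac1{\log2}\sum_{i\neq j}p_i\log\Bigl(1+\frac{p_j}{p_i}\Bigr)\leq\frac{n-1}{\log n}H(p).\]
The inequality is strict if $n\geq3$ and $p$ is not uniform.
\end{lemma}

\begin{proof}
For $n=2$, this is an identity. Let $n=d+1\geq3$ and $a=d(1-\log d/\log n)\in(0,d)$. Put
\[\psi(t)=at\log t-(1-t)\log(1-t),\qquad\Psi(p)=\sum_i\psi(p_i).\]
We claim that $\Psi\geq0$ on the simplex, with equality only at the vertices and the centre.

The function $\psi$ is strictly convex on some $[0,t_0]$ and strictly concave on $[t_0,1]$. So, at a minimum of $\Psi$, at most one coordinate exceeds $t_0$ and the remaining ones are equal. It thus suffices to study $G(y)=\Psi(1-dy,y,\dots,y)$ for $0\leq y\leq1/n$. We have $G(0)=G(1/n)=G'(1/n)=0$ and
\[G''(y)=\frac{d\,(a-1+(d-a)y)}{y(1-y)(1-dy)}.\]
The numerator is increasing, and the boundary values force it to change sign. So $G$ is first strictly concave and then strictly convex. The boundary values now give $G>0$ on $(0,1/n)$, which proves the claim.

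For each $l$, apply the induction hypothesis to $(p_i/(1-p_l))_{i\neq l}$ and multiply by $1-p_l$. Sum over $l$ and divide by $n-2$. The left side of the lemma is then at most
\[\frac{dH(p)+\sum_l(1-p_l)\log(1-p_l)}{\log d}=\frac{d}{\log n}H(p)-\frac{\Psi(p)}{\log d}.\qedhere\]
\end{proof}

\begin{proposition}\label{p.log}
$s_d>\log_2n$.
\end{proposition}

\begin{proof}
Put $s=\log_2n$ and $\Pi(w)=\prod_jc_j(w)^{-s/d}$. Let $p$ be the probability vector proportional to $(1/c_i(w))_i$. By \eqref{e.columns}, Jensen's inequality and Lemma \ref{l.BC},
\[\log\sum_i\frac{\Pi(wi)}{\Pi(w)}=\log\sum_i\prod_{j\neq i}\Bigl(1+\frac{p_j}{p_i}\Bigr)^{-s/d}\geq H(p)-\frac sd\sum_{i\neq j}p_i\log\Bigl(1+\frac{p_j}{p_i}\Bigr)\geq0.\]
If $w$ is regular, then Lemma \ref{l.basic}(a) and compactness improve the lower bound $0$ to a constant $\eps>0$.

Let $w$ be regular with last letter $j$. Apply the inequality to $w,wj,wj^2,\dots$. Since $\Pi(wj^m)\to0$, we get
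\[\sum_{m\geq0}\sum_{i\neq j}\Pi(wj^mi)\geq e^\eps\,\Pi(w).\]
The words $wj^mi$ are regular and form a prefix-free set. By iteration, there are finite prefix-free sets of regular words on which the sum of $\Pi$ is arbitrarily large.

For regular words, $\Pi(w)\asymp\|M_w\|_1^{-ns/d}$. So there are a finite prefix-free set $\mathcal W$ and $\beta>ns/d$ with $\sum_{w\in\mathcal W}\|M_w\|_1^{-\beta}>1$. The concatenations of words of $\mathcal W$ are all distinct, and $\|\cdot\|_1$ is submultiplicative. Hence $\beta_d\geq\beta>ns/d$. As $\beta_d<n$, \eqref{e.sandwich} gives $s_d>s$.
\end{proof}

\begin{remark}
De Leo \cite{DL} gives the bounds $\beta_3\geq2.74$ and $\beta_4>3$. With \eqref{e.sandwich} and Proposition \ref{p.lower}, they yield $\dH(R_3)\geq2.055$ and $\dH(R_4)>2.4$.
\end{remark}

\section{Upper bounds on the size of Rauzy gaskets}\label{s.upper}

For a convex body $E\subset\Delta$, let $a_1(E)\geq\dots\geq a_d(E)$ be the semi-axes of its John ellipsoid. Up to constants, they are monotone in $E$, and the number of balls of radius $r$ needed to cover $E$ is
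\begin{equation}\label{e.cover}
N_r(E)\asymp\prod_j\max\{1,a_j(E)/r\}.
\end{equation}
Taking $r=a_{\lceil s\rceil}(E)$ shows that the Hausdorff content satisfies $\mathcal H^s_\infty(E)\leq C\prod_ja_j(E)^{\theta_j(s)}$ for $0<s\leq d$.

A direct computation gives $\diam\Delta_{i^m}\leq C/(m+1)$. Each point of $R_d$ has a \emph{code}: an infinite word such that the point lies in $\Delta_w$ for all of its prefixes $w$. Only countably many points have an eventually constant code.

\begin{lemma}\label{l.shape}
For every word $w$, we have $\vol\Delta_w=\vol\Delta/\prod_jc_j(w)$. If $w$ is regular, then
\[\prod_ja_j(\Delta_w)^{\theta_j(s)}\leq C\varphi^s(w),\]
and $f_w(E)$ lies in a translate of $C\diam(E)\,\Delta_w$ for every $E\subset\Delta$. In particular, $\mathcal H^s_\infty(f_w(E))\leq C\varphi^s(w)\diam(E)^s$.
\end{lemma}

\begin{proof}
Write $f_w=P\circ\pi$, where $\pi\colon\Delta\to\Delta$ is the projectivization of $\operatorname{diag}(c(w))$ and $P=M_w\operatorname{diag}(c(w))^{-1}$. The linear map $P$ preserves the sum of the coordinates, and $\Delta_w=P(\Delta)$. This gives the volume.

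If $w$ is regular, then $\pi$ is $C$-Lipschitz, which gives the claim on $f_w(E)$. Let $P_0$ be the restriction of $P$ to $\one^\perp$. The vector $Pe_1$ is at distance $n^{-1/2}$ from $\one^\perp$, so
\[a_1(\Delta_w)\cdots a_j(\Delta_w)\asymp\|\wedge^jP_0\|\leq\sqrt n\,\|\wedge^{j+1}P\|\asymp\varphi^j(w).\]
Non-integer values of $s$ follow by taking geometric means.
\end{proof}

\subsection{The critical Hausdorff measure}

The cylinders accumulating at a parabolic point are much cheaper to cover together than one by one. This mechanism is familiar from the conformal setting \cite{Su}.

\begin{proposition}\label{p.measure}
$\mathcal H^{s_d}(R_d)=0$.
\end{proposition}

\begin{proof}
We start with a quasi-multiplicativity property, as in \cite{J}. Take $B$ from Lemma \ref{l.connect} with $\eps=1/3$. For any words $v,w$ and any two values of $j$, some $b\in B$ satisfies $\|\wedge^jM_{vbw}\|\geq\kappa\|\wedge^jM_v\|\,\|\wedge^jM_w\|$ for both values. By \eqref{e.wedge} and the pigeonhole principle, there is $\kappa_0>0$ with the following property. For every $t\in[0,d]$, every word $v$ and every finite set $\mathcal W$ of words, some $b\in B$ satisfies
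\begin{equation}\label{e.quasi}
\sum_{w\in\mathcal W}\varphi^t(vbw)\geq\kappa_0\,\varphi^t(v)\sum_{w\in\mathcal W}\varphi^t(w).
\end{equation}

Put $s=s_d$, so that $1<s<d$. We claim that
\begin{equation}\label{e.bounded}
\sum_{w\in\mathcal W}\varphi^s(w)\leq1/\kappa_0\qquad\text{for every prefix-free set }\mathcal W.
\end{equation}
Otherwise, $\kappa_0\sum_{w\in\mathcal W}\varphi^t(w)>1$ for some finite prefix-free $\mathcal W$ and some $t\in(s,d)$. Start from the empty word, and repeatedly replace each word $v$ by the words $vbw$ in \eqref{e.quasi}. We obtain prefix-free sets on which the sum of $\varphi^t$ tends to infinity. This contradicts $t>s_d$.

Fix a large integer $Q$, and let $\mathcal U=\{1^m2:Q\leq m<2Q\}$. The singular values of $M_1^m$ are comparable to $m,1,\dots,1,1/m$. Hence
\[\sum_{u\in\mathcal U}\varphi^s(u)\asymp Q^{\alpha-s},\qquad\text{where }\alpha=1-\theta_d(s)>0.\]
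For a regular word $v$, choose $b$ by \eqref{e.quasi} with $t=s$ and $\mathcal W=\mathcal U$, and put $\mathcal S(v)=\{vbu:u\in\mathcal U\}$. Then
\begin{equation}\label{e.mass}
\sum_{w\in\mathcal S(v)}\varphi^s(w)\geq C^{-1}Q^{\alpha-s}\varphi^s(v).
\end{equation}
All the corresponding cylinders lie in $f_v(\Delta_{b1^Q})$, and $\diam\Delta_{b1^Q}\leq C/Q$. By Lemma \ref{l.shape},
\begin{equation}\label{e.saving}
\mathcal H^s_\infty\Bigl(\bigcup_{w\in\mathcal S(v)}\Delta_w\Bigr)\leq CQ^{-s}\varphi^s(v)\leq CQ^{-\alpha}\sum_{w\in\mathcal S(v)}\varphi^s(w).
\end{equation}

We now exhaust $R_d$ by such families. Let $L=2Q+\max_{b\in B}|b|$, and let $\mathcal V_0$ be the set of letters. Given $\mathcal V_j$, put $\mathcal S_j=\bigcup_{v\in\mathcal V_j}\mathcal S(v)$. Consider the regular words that extend a word of $\mathcal V_j$ by at least $L$ letters and have no prefix in $\mathcal S_j$. Let $\mathcal V_{j+1}$ consist of those that are minimal for the prefix order.

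The sets $\mathcal S_j$ are disjoint and their union is prefix-free. By \eqref{e.bounded} and \eqref{e.mass}, $\sum_j\sum_{v\in\mathcal V_j}\varphi^s(v)<\infty$. For each $j$, every code that is not eventually constant has a prefix in $\mathcal S_0\cup\dots\cup\mathcal S_{j-1}\cup\mathcal V_j$. So \eqref{e.bounded}, \eqref{e.saving} and Lemma \ref{l.shape} give
\[\mathcal H^s_\infty(R_d)\leq CQ^{-\alpha}+C\sum_{v\in\mathcal V_j}\varphi^s(v).\]
Letting $j\to\infty$ and then $Q\to\infty$, we get $\mathcal H^s_\infty(R_d)=0$. This is equivalent to $\mathcal H^s(R_d)=0$.
\end{proof}

\subsection{The box dimension}

\begin{proposition}\label{p.box}
The upper box dimension of $R_d$ is at most $s_d$.
\end{proposition}

\begin{proof}
Let $s_d<s<d$ and $k=\lfloor s\rfloor\geq1$. Given a small $r>0$, call a regular word $w$ \emph{large} if $a_{k+1}(\Delta_w)>r$. The letters are large. Large words satisfy $r^s\leq C\varphi^s(w)$, so there are finitely many of them.

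For a large word $w$ with last letter $i$, let $Q=Q(w)\geq0$ be the least integer such that $wi^Qj$ is not large for some $j\neq i$. The sets $\Delta_{wi^Q}$ cover $R_d$, as one sees by taking for $w$ the longest large prefix of a code.

By Lemma \ref{l.shape}, $a_l(\Delta_{wi^mj})\leq Ca_l(\Delta_w)/(m+1)$ for all $l$ and $m$. The minimality of $Q$ then gives $(Q+1)r\leq Ca_{k+1}(\Delta_w)$. Since $wi^Qj$ is not large, \eqref{e.cover} yields
\[N_r(\Delta_{wi^Qj})\leq C\prod_{l\leq k}\frac{a_l(\Delta_w)}{(Q+1)r}\leq\frac{C\varphi^s(w)r^{-s}}{Q+1}.\]
For convex bodies $E\subset E'$, \eqref{e.cover} implies $N_r(E')\leq CN_r(E)\vol E'/\vol E$. By \eqref{e.columns} and Lemmas \ref{l.basic}(a) and \ref{l.shape}, we have $\vol\Delta_{wi^Q}\leq C(Q+1)\vol\Delta_{wi^Qj}$. Hence $N_r(\Delta_{wi^Q})\leq C\varphi^s(w)r^{-s}$. Summing over $w$, we get $N_r(R_d)\leq Cr^{-s}\sum_w\varphi^s(w)$, and the series converges.
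\end{proof}

Theorem \ref{t.A} follows from Propositions \ref{p.lower}, \ref{p.measure} and \ref{p.box}. Together with Propositions \ref{p.asymp} and \ref{p.log}, it gives Theorem \ref{t.B}.

\end{document}
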